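# The branch set of a stationary integral varifold has codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a stationary integral $m$-varifold in an open subset of Euclidean space, of any codimension and multiplicity. We prove that the singular points at which some tangent cone is a plane form a set of Hausdorff dimension at most $m-2$. This bound is sharp. Outside a set of dimension at most $m-2$, every singular point has a unique tangent cone, which is a nonplanar union of half-planes and is approached at a power rate. Consequently the singular set is $(m-1)$-rectifiable, and Almgren's codimension-two bound holds for every stationary integral varifold without such tangent cones.

## 1. Introduction

Let $m\ge2$ and $n\ge1$, and let $V$ be an integral $m$-varifold in an open set $U\subset\mathbb R^{m+n}$, with weight $\mu$. Write $V_{p,r}$ for the image of $V$ under $X\mapsto (X-p)/r$, and $\mu_{p,r}$ for its weight.

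If $V$ is stationary, a point of $\operatorname{spt}\mu$ is *regular* when $V$ is, near that point, an integer multiple of a smooth embedded minimal submanifold. The other points of the support form $\operatorname{Sing}V$. The *branch set* $\operatorname{Sing}_{\rm flat}V$ consists of the singular points at which at least one tangent cone is a plane with multiplicity. An *open book* is a stationary finite sum of $m$-dimensional half-planes, repetitions allowed, bounded by a common $(m-1)$-dimensional subspace. Planes with multiplicity count as open books.

**Theorem A.** *If $V$ is stationary, then $\dim_{\mathcal H}\operatorname{Sing}_{\rm flat}V\le m-2$.*

This is sharp in every codimension: take the sum of a catenoid and one of its tangent planes, times $\mathbb R^{m-2}$.

**Theorem B.** *Suppose that $V$ has locally bounded generalized mean curvature. There is a set $Z$ with $\dim_{\mathcal H}Z\le m-2$ such that at each $p\in\operatorname{spt}\mu\setminus Z$ the tangent cone $\mathcal C_p$ is unique and is an open book. Moreover, for some $\alpha=\alpha(p)\in(0,1)$ and all small $r$,*
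$$
\Big|\int\zeta\,d\mu_{p,r}-\int\zeta\,d\|\mathcal C_p\|\Big|\le r^\alpha\|\zeta\|_{C^1}\quad(\zeta\in C^1_c(\mathbf B_1)),\qquad
\sup_{\operatorname{spt}\mu_{p,r}\cap\mathbf B_4}\operatorname{dist}(\cdot,\operatorname{spt}\mathcal C_p)\le r^\alpha .
$$

By isometric embedding, Theorem B applies to stationary integral varifolds in any smooth Riemannian manifold.

**Corollary C.** *Let $V$ be stationary in $U\subset\mathbb R^{m+n}$.*

1. *Outside a set of dimension at most $m-2$, each singular point has a unique tangent cone, and it is a nonplanar open book.*
2. *$\operatorname{Sing}V$ is countably $(m-1)$-rectifiable.*
3. *If no tangent cone of $V$ is a nonplanar open book, then $\dim_{\mathcal H}\operatorname{Sing}V\le m-2$.*

Area-minimizing integral currents satisfy the hypothesis of (3) in the interior. Thus (3) contains Almgren's dimension bound in Euclidean space, with minimality used only to exclude nonplanar open books.

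### Previous results

Allard [All72] proved that the regular set is dense. Hirsch and Spolaor proved $\dim\operatorname{Sing}V\le m-1$ for two-valued stationary Lipschitz graphs [HS24], and $\mathcal H^m(\operatorname{Sing}V)=0$ for stationary hypercurrents of density at most two [HS25]. The best general results are in two preprints of OpenAI. For all stationary integral varifolds in Euclidean space they prove $\mathcal H^m(\operatorname{Sing}V)=0$ [O1] and $\dim\operatorname{Sing}V\le m-1$ [O2]. Naber and Valtorta [NV] proved that $\operatorname{Sing}V\setminus\operatorname{Sing}_{\rm flat}V$ is $(m-1)$-rectifiable. These results leave open a branch set of positive $\mathcal H^{m-1}$ measure, even an unrectifiable one.

The bound $m-2$ was known in special classes, notably area-minimizing currents [Alm, DS] and stationary multivalued $C^{1,\alpha}$ graphs [SW, Lu]. See [BMW, KMW] for results under topological or $\varepsilon$-regularity hypotheses. Uniqueness of open-book tangent cones was known for $m=1$ [AA], and under assumptions such as multiplicity one [Si93] or stability with a structural condition [MW]. To my knowledge, none of the three statements above was known for general stationary integral varifolds.

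### Method and inputs

The main new observation is Lemma 2.2. The distance of a mass ratio from $\frac12\mathbb Z$ is bounded *linearly* by the drops in the monotonicity formula at $m$ affinely independent points. No graphical structure is needed. A counting argument turns this into power decay outside a set of dimension $m-2$, which proves Theorem B.

At a branch point with power decay, we compare $V$ with a slowly changing family of exact minimal graphs. We show that the resulting frequency is bounded and stays strictly above one. Such a frequency is incompatible with an $(m-1)$-dimensional spine, and Theorem A follows.

Theorem B uses only classical results. Theorem A also uses one recent result, the signed excess theorem of the preprint [O1], stated below as Theorem S. It is available in Euclidean space, and I claim Theorem A only there.

### Conventions

Ambient balls are $\mathbf B$, and balls in $\mathbb R^m$ are $B$. The projection onto the tangent plane of $V$ is $P$. We write $v^\perp=v-Pv$ and $\operatorname{div}_PY=\operatorname{tr}(P\,DY)$. Basic varifold theory is taken from [Si83]. We use the weights
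$$\phi_t(y)=(1-|y|^2/t^2)_+^4,\qquad \psi_t(y)=8(1-|y|^2/t^2)_+^3,$$
so that $\nabla\phi_t=-\psi_t\,y/t^2$. A dot denotes differentiation in the logarithm of the radius.

The density theorem for $\mathcal H^\sigma_\infty$ [Fe, 2.10.19] and its upper semicontinuity on compact sets give the following standard fact, valid for arbitrary sets.

**(H)** If $\mathcal H^\sigma(\Sigma)>0$, there are $p\in\Sigma$ and $r_j\to0$ such that the closures of $r_j^{-1}(\Sigma-p)\cap\mathbf B_{1/8}$ converge in Hausdorff distance to a set of positive $\mathcal H^\sigma$ measure.

## 2. Quantization of mass ratios and proof of Theorem B

The first lemma is a form of Allard's strong constancy lemma [All86]; compare [O1, §2.1].

**Lemma 2.1.** *Let $\nu\ge0$ be a measure on $B_2$ of mass at most $\Lambda$. Suppose that $|\int\operatorname{div}Y\,d\nu|\le\epsilon\sup|DY|$ for all $Y\in C^1_c(B_2;\mathbb R^m)$, and that $|\nu-\mathcal N dx|(B_2)\le\epsilon$ for some function $\mathcal N$ with nonnegative integer values. Then $|\nu-q\,dx|(B_1)\le C(m,\Lambda)\epsilon$ for some integer $q\ge0$.*

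*Proof.* We may assume that $\epsilon>0$ is small. By Hahn–Banach, $\nabla\nu=\operatorname{div}\Xi$ in $B_2$ for a matrix measure $\Xi$ of mass at most $\epsilon$. The distribution $u=\sum\partial_i\partial_j\Delta^{-1}\Xi_{ij}$ satisfies $|u(\zeta)|\le C\epsilon\|\zeta\|_{C^1}$ for $\zeta\in C_c^\infty(B_2)$. The difference $\nu-u$ is harmonic, with gradient $\operatorname{div}\Xi-\nabla u$. Hence $\nu-u=c+O(\epsilon)$ on $B_{7/4}$ for a constant $c$ with $|c|\le C$.

Mollify and apply the Calderón–Zygmund weak $(1,1)$ inequality to $u$. Together with the second hypothesis, this gives
$$|\{|\mathcal N-c|>t\}\cap B_{3/2}|\le C\epsilon/t\qquad(t>0).$$
Taking $t$ to be a large multiple of $\epsilon$ gives an integer $q\ge0$ with $|c-q|\le C\epsilon$. Taking $t=1/2$ gives $|\{\mathcal N\ne q\}\cap B_{3/2}|\le C\epsilon$. So the negative part of $\nu-q\,dx$ has mass at most $C\epsilon$ in $B_{3/2}$. Testing $\nu-q\,dx=u+O(\epsilon)$ with a cutoff bounds the positive part in $B_1$. ∎

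Put $c_m=(\int_{\mathbb R^m}\phi_1)^{-1}$.

**Lemma 2.2.** *Let $V$ be an integral varifold in $\mathbf B_{10}$ with mass at most $\Lambda$ and mean curvature bounded by $\kappa$. Let $\tau_1,\dots,\tau_{m-1}$ be orthonormal vectors. Then*
$$\operatorname{dist}\Big(c_m\int\phi_1(X)\,d\mu,\ \tfrac12\mathbb Z\Big)\le C(m,n,\Lambda)\,\mathcal E,\qquad
\mathcal E=\kappa+\int\Big(|X^\perp|^2+\sum_{i<m}|\tau_i^\perp|^2\Big)d\mu .$$

*Proof.* Write $X=y+v$, with $y$ in the span of the $\tau_i$ and $v$ orthogonal to it. Then $\int|v^\perp|^2d\mu\le C\mathcal E$. Put $\rho=|v|$, $\tau_m=v/\rho$, $\Psi(X)=(y,\rho)\in\mathbb R^m$, and $\nu=\Psi_\#\mu$.

For a field $Y$ on $\{\rho>0\}$ let $\bar Y=\sum_{k\le m}(Y_k\circ\Psi)\tau_k$. Since $D\tau_m=\rho^{-1}(\mathrm{Id}-\sum_{i\le m}\tau_i\otimes\tau_i)$,
$$\operatorname{div}_P\bar Y=\operatorname{div}Y-\sum_{i,k\le m}\partial_iY_k\,\langle\tau_i^\perp,\tau_k^\perp\rangle+\frac{Y_m}{\rho}\sum_{i\le m}|\tau_i^\perp|^2. \tag{2.1}$$
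The Jacobian of $\Psi$ along $V$ is $\det(\delta_{ik}-\langle\tau_i^\perp,\tau_k^\perp\rangle)^{1/2}=1+O(\sum_{i\le m}|\tau_i^\perp|^2)$.

On the ball of radius $4$ about $(0,5)$ we have $\rho\ge1$. By (2.1) and the area formula, $\nu$ satisfies the hypotheses of Lemma 2.1 on this ball, with $\epsilon=C\mathcal E$. Thus, for some integer $q$,
$$|\nu-q\,dy\,d\rho|\big(B_2((0,5))\big)\le C\mathcal E. \tag{2.2}$$

We now move the test function into this smaller ball. Choose $\chi\in C_c^\infty(4,6)$ with integral one, and set
$$\bar\phi(y)=\int_0^\infty\phi_1(y,u)\,du,\qquad a(y,\rho)=\frac1\rho\int_0^\rho\big(\phi_1(y,u)-\bar\phi(y)\chi(u)\big)\,du .$$
Then $a$ is a $C^1$ function of $(y,\rho^2)$, supported in $\{|y|\le1,\ \rho\le6\}$. At every point, including those with $\rho=0$,
$$\operatorname{div}_P(av)=\partial_\rho(\rho a)+a\sum_{i<m}|\tau_i^\perp|^2-\frac{\partial_\rho a}{\rho}|v^\perp|^2-\sum_{i<m}\partial_ia\,\langle\tau_i^\perp,v^\perp\rangle .$$
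Integrating gives $\int\phi_1\,d\mu=\int\bar\phi\chi\,d\nu+O(\mathcal E)$. By (2.2) this equals $q\int\bar\phi\,dy+O(\mathcal E)=q/(2c_m)+O(\mathcal E)$. ∎

**Proof of Theorem B.** By Almgren's stratification [Alm, Wh], outside a set of dimension at most $m-2$ some tangent cone is invariant under an $(m-1)$-dimensional space of translations. Such a cone is an open book, so the density $\Theta$ lies in $\frac12\mathbb Z$ at these points.

Work in a compact subset of $U$ and at small radii, where mean curvature and mass ratios are bounded. Set
$$\theta(p,r)=c_mr^{-m}\int\phi_r(X-p)\,d\mu+C_1r .$$
For $C_1$ large, the first variation of $\phi_r(X-p)(X-p)$ gives
$$\dot\theta\ge r+c_mr^{-m-2}\int\psi_r(X-p)\,|(X-p)^\perp|^2d\mu .$$
Thus $W(p,r)=\theta(p,r)-\Theta(p)$ decreases to zero as $r\downarrow0$, and
$$r+r^{-m-2}\int_{\mathbf B_{20r}(p)}|(X-p)^\perp|^2d\mu\le C\big(W(p,80r)-W(p,r)\big). \tag{2.3}$$

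Let $\Sigma$ be the set of support points in our compact set with $\Theta(p)\in\frac12\mathbb Z$ and $W(p,r_0)\le\frac14$. Countably many such sets cover the points under consideration. For $p\in\Sigma$ and $r\le r_0$ we have $W(p,r)=\operatorname{dist}(\theta(p,r),\frac12\mathbb Z)$.

Fix an integer $A\ge80$. Suppose that $p_0,\dots,p_{m-1}\in\Sigma$ lie within distance $r\le r_0/A$ of $p_0$, and that each $p_i$ has distance at least $r/A$ from the affine span of its predecessors. As in the usual cone-splitting argument (cf. [NV]), write $p_i-p_0=(X-p_0)-(X-p_i)$. Apply Lemma 2.2 to $V_{p_0,r}$, with an orthonormal basis of the span of the $p_i-p_0$. By (2.3),
$$W(p_0,r)\le C_A\sum_{i=0}^{m-1}\big(W(p_i,80r)-W(p_i,r)\big). \tag{2.4}$$
Choose $\eta>0$ with $mC_A\eta<1-\eta$.

Take nested grids of half-open cubes, those of generation $k\ge1$ having diameter $r_k=r_0A^{-k}$. Keep only the cubes that meet $\Sigma$. For a cube $\mathcal Q$ of generation $k$ put
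$$W(\mathcal Q)=\sup_{p\in\Sigma\cap\mathcal Q}W(p,80r_k).$$
Each child $\mathcal Q'$ satisfies $W(\mathcal Q')\le W(\mathcal Q)$. Call it *slow* if $W(\mathcal Q')>(1-\eta)W(\mathcal Q)$.

Each slow child contains a point $p\in\Sigma$ with $W(p,r_k)>(1-\eta)W(\mathcal Q)$. For this point $W(p,80r_k)-W(p,r_k)<\eta W(\mathcal Q)$. By (2.4) and the choice of $\eta$, no $m$ of these points are independent in the above sense. Hence they all lie within $r_k/A$ of one affine $(m-2)$-plane. So a cube has at most $C_0A^{m-2}$ slow children, where $C_0=C_0(m,n)\ge1$.

Fix $\tau>0$. The number of descending chains of $k$ steps from a given cube, with fewer than $\tau k$ steps that are not slow, is at most
$$2^k(C_0A^{m-2})^kA^{(m+n)\tau k}.$$
The points whose chain from generation one has this property for infinitely many $k$ therefore form a set of dimension at most $m-2+(m+n)\tau+\log_A(2C_0)$. At every other point of $\Sigma$,
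$$W(p,r)=O(r^{2\alpha})\quad\text{for some }\alpha\in(0,1). \tag{2.5}$$
The set where (2.5) fails does not depend on $A$ or $\tau$. Letting $A\to\infty$ and $\tau\to0$ shows that its dimension is at most $m-2$.

Suppose (2.5) holds. For $\zeta\in C^1_c(\mathbf B_1)$, the first variation of $\zeta X$ and (2.3) give
$$r\frac d{dr}\int\zeta\,d\mu_{p,r}=-\int\langle X^\perp,\nabla\zeta\rangle\,d\mu_{p,r}+O(r)\|\zeta\|_{C^0}=O(r^\alpha)\|\zeta\|_{C^1}.$$
So the weights converge at rate $r^\alpha$. Tangent cones are integral, hence determined by their weights, and uniqueness follows.

If a point of $\operatorname{spt}\mu_{p,r}\cap\mathbf B_{1/2}$ has distance $d$ from the cone, a bump function and the lower mass bound give $d^{m+1}\le Cr^\alpha$. Rescale and decrease $\alpha$ to obtain the stated estimates. ∎

## 3. The linear problem

Following the idea of [O2] (see also [HS24]), we record a blow-up only through its quadratic moments. A *model* on a connected open set $\Omega\subset\mathbb R^m$ consists of Radon measures $\mathsf h,\mathsf m$ (scalar), $\mathsf j$ (vector) and $\mathsf T$ (symmetric matrix) such that, for some constant $C$,
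$$\begin{pmatrix}\mathsf h&\mathsf j^t\\ \mathsf j&\mathsf T\end{pmatrix}\ge0,\quad \nabla\mathsf h=2\mathsf j,\quad \operatorname{div}\mathsf j=\operatorname{tr}\mathsf T,\quad \nabla\mathsf m=2\operatorname{div}\mathsf T,\quad -C\operatorname{tr}\mathsf T\le\mathsf m\le\operatorname{tr}\mathsf T. \tag{3.1}$$
For example, a harmonic function $u$ gives $\mathsf h=u^2$, $\mathsf j=u\nabla u$, $\mathsf T=\nabla u\otimes\nabla u$, $\mathsf m=|\nabla u|^2$.

**Proposition 3.1.** *Consider a model with $\mathsf h\ne0$, and let $b>0$. If every point $p$ of a compact set $\Sigma\subset\Omega$ satisfies*
$$\mathsf h(B_t(p))=O(t^{m+2+2b})\quad\text{as }t\to0, \tag{3.2}$$
*then $\dim_{\mathcal H}\Sigma\le m-2$.*

*Proof.* For $\bar B_t(p)\subset\Omega$, center the weights at $p$, put $\xi=x-p$, and define
$$H=t^{-m-2}\!\int\psi_t\,d\mathsf h,\quad I=t^{-m-2}\!\int\psi_t\,\xi\cdot d\mathsf j,\quad R=t^{-m-2}\!\int\psi_t\,d\mathsf T(\xi,\xi),\quad F=t^{-m}\!\int\phi_t\,d\mathsf m .$$
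Testing the three equations of (3.1) with $\psi_t\xi$, $\phi_t$ and $\phi_t\xi$ gives
$$\dot H=2I-2H,\qquad I=t^{-m}\!\int\phi_t\,d\operatorname{tr}\mathsf T\ge F,\qquad \dot F=2R-2I .$$
Positivity gives $I^2\le HR$, and hence $\Delta_c:=R-2cI+c^2H\ge0$. For $c\ge1$ we obtain the Weiss-type formula
$$(F-cH)^{\boldsymbol\cdot}-2(c-1)(F-cH)=2\Delta_c+2(c-1)(I-F)\ge0 . \tag{3.3}$$
Thus $t^{2-2c}(F-cH)$ is nondecreasing.

Let $p$ satisfy (3.2). Since $\Delta\mathsf h=2\operatorname{tr}\mathsf T$, we have $H+|F|=O(t^{2b})$. Using (3.3) with $c<1+b$ and letting $c\uparrow1+b$ gives $F\ge(1+b)H$ at all radii.

Suppose $H(t_1)>0$ and put $c_1=F(t_1)/H(t_1)$. By (3.3), $F\le c_1H$ for $t\le t_1$. So $\hat H=2c_1H-F$ lies between $c_1H$ and $2c_1H$, and
$$\dot{\hat H}\le6c_1|I|-2R\le5c_1^2H\le5c_1\hat H .$$
Therefore
$$H(t)\ge\tfrac12(t/t')^{5c_1}H(t')\qquad(0<t\le t'\le t_1), \tag{3.4}$$
and $F/H$ is nondecreasing.

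Every point outside $\operatorname{spt}\mathsf h$ satisfies (3.2). Hence (3.4) shows that $\operatorname{spt}\mathsf h$ is open, so it equals $\Omega$. The limit $N(p)=\lim_{t\to0}F/H\ge1+b$ therefore exists on $\Sigma$, and it is a Borel function.

Suppose $\mathcal H^\sigma(\Sigma)>0$ with $\sigma>m-2$. By the theorems of Frostman and Lusin we may assume that $N$ is continuous on $\Sigma$. Choose $p_0$ and $r_j$ by (H), and put $c=N(p_0)>1$. Rescale the model about $p_0$ by $r_j$, normalizing so that $H(0,1)=1$. By (3.4) and (3.1), a subsequence converges to a model on $\mathbb R^m$ with these properties:

- $H(0,1)=1$, and $F(0,t)=cH(0,t)$ for all $t$;
- $F(p,t)\ge cH(p,t)$ for all $t$ and all $p$ in a set $\Sigma'\ni0$ with $\mathcal H^\sigma(\Sigma')>0$.

Equality in (3.3) at the origin gives $\mathsf m=\operatorname{tr}\mathsf T=\frac12\Delta\mathsf h$ and $x\cdot\mathsf j=c\mathsf h$. So $\mathsf h$ and $\mathsf m$ are homogeneous distributions, of degrees $2c$ and $2c-2$. For $p\in\Sigma'$ it follows that
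$$t^{2-2c}(F-cH)(p,t)=(F-cH)(p/t,1)\longrightarrow0\qquad(t\to\infty).$$
The left side is nonnegative and nondecreasing, so it vanishes. Thus $\Delta_c(p,t)=0$ for all $t$, and positivity of the matrix in (3.1) gives
$$(x-p)\cdot\mathsf j=c\,\mathsf h,\qquad \mathsf T(x-p)=c\,\mathsf j\qquad(p\in\Sigma').$$

The span of $\Sigma'$ contains a hyperplane, say $\{x_1=0\}$. Subtracting the identities at $p$ and at $0$ shows that $\mathsf j_1$ and $\mathsf T_{11}$ are the only nonzero components of $\mathsf j$ and $\mathsf T$. Hence
$$x_1\mathsf j_1=c\,\mathsf h,\qquad x_1\mathsf T_{11}=c\,\mathsf j_1,\qquad \partial_1\mathsf j_1=\mathsf T_{11}.$$
Differentiating the first identity gives $(1+c)\mathsf j_1=2c\,\mathsf j_1$. Since $c>1$, we get $\mathsf j_1=0$ and $\mathsf h=0$, a contradiction. ∎

## 4. Estimates relative to a minimal graph

### 4.1 Notation and the signed excess theorem

Fix $Q\ge1$ and write $X=(x,x')\in\mathbb R^m\times\mathbb R^n$. Let $S$ be the graph of a function $f$ on $\mathbb R^m$ with small $C^6$ norm, and let $\pi$ be the nearest-point projection onto $S$. We identify $S$ with $\mathbb R^m$, so that $\operatorname{vol}_S=\mathcal A\,dx$. Put
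$$z=X-\pi(X),\qquad y=\text{the }\mathbb R^m\text{-coordinate of }\pi(X).$$
Functions and fields on $S$ are evaluated at $y$ unless indicated otherwise. On $T_yS$ define the tilt form $T(\xi,\eta)=\langle\xi^\perp,\eta^\perp\rangle$, and set
$$e=\operatorname{tr}T,\qquad M=\pi_\#\mu-Q\operatorname{vol}_S .$$
If $\mathsf n(x)$ is the normal projection of $S$ at $(x,f(x))$, Taylor's formula gives
$$z=\mathsf n(x)\big(0,x'-f(x)\big)+O(|z|^2). \tag{4.1}$$

**Theorem S** ([O1, Theorem 3.1], restated in [O2, §3.2]). *There are $J\ge6$, $\epsilon_0>0$ and $C$, depending only on $m,n,Q$, with the following property. Let $\|f\|_{C^J}\le\epsilon_0$, and let $S$ be minimal over $B=B_{10l}(y_0)$. Let $V$ be a stationary integral varifold in the part of the unit normal tube above $B$. Suppose that $0<d\le\epsilon_0$ and*
$$|M|(B)+\int_{\pi^{-1}B}(e+|z|^2)\,d\mu\le d\,l^m,\qquad l+\sup_{\operatorname{spt}\mu}|z|\le d^{1/7}.$$
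*Then every Lipschitz $\chi\ge0$ supported in $B_{l/2}(y_0)$ satisfies*
$$2\int\chi\,dM\le\int\chi\,(e+C|z|^2)\,d\mu+C\,l^{m+1}\operatorname{Lip}(\chi)\,\frac{d}{\log^2d}.$$

This is a special case of the cited theorem. There $S$ need not be minimal, any positive exponent may replace $1/7$, and the gain is better than every power of $1/|\log d|$. We have left room in the radii so that the normalization of coordinates is immaterial.

### 4.2 Fits

In this section constants depend only on $m,n,Q$. Let $K$ be a large integer and let $\lambda>0$ be small. Let $s>0$ be small depending on $K$, and put
$$\delta=s^K .$$
We write $O^*(\delta^k)$ for a quantity bounded by $s^{-C}\delta^k$, where **the exponent $C$ does not depend on $K$**. For large $K$ such a factor costs an arbitrarily small power of $\delta$.

Let $V$ be stationary and integral in $B_1\times\mathbb R^n$, with
$$\mu(\mathbf B_l(X))\le Cl^m\ \text{ for all }X,l,\qquad \big|\mu(B_{1/2}\times\mathbb R^n)-Q|B_{1/2}|\big|\le\tfrac14|B_{1/2}|. \tag{4.2}$$
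Define $\mathcal B_f(\zeta)=\int\langle\zeta(x),x'-f(x)\rangle\,d\mu$. An *$(s,\lambda)$-fit* is a solution $f$ of the minimal surface system on $\bar B_1$ such that
$$\|f\|_{C^J}\le\lambda^J,\qquad |x'-f(x)|\le\delta\text{ on }\operatorname{spt}\mu,\qquad |\mathcal B_f(\zeta)|\le\delta^{3/2}\|\zeta\|_{C^2}\quad(\zeta\in C_c^2(B_1;\mathbb R^n)).$$
Fix a fit and extend it to $\mathbb R^m$ with $C^J$ norm at most $C\lambda^J$.

Let $\mathrm{II}$, $A$ and $\mathcal J$ be the second fundamental form, shape operator and Jacobi operator of $S$. Put $G=\mathrm{Id}-A_z$. Let $Y$ be a tangent field and $\eta$ a normal field. Set $\hat\eta=\eta-\sum_i\langle z,\nabla_i\eta\rangle\tau_i$, where $\tau_i$ is an orthonormal frame of $S$ and $\nabla$ denotes the tangent or normal connection. Above $B_1$ we have
$$\begin{aligned}
\operatorname{div}_Pz&=e+O(\lambda|z|^2+\lambda|z|e),\\
\operatorname{div}_P(GY)&=\operatorname{div}_SY-T:\nabla Y+O\big(\lambda|z|e|\nabla Y|+\lambda(e+|z|^2)|Y|\big),\\
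\operatorname{div}_P\hat\eta&=-\langle z,\mathcal J\eta\rangle+O\big((e+|z|^2)\|\eta\|_{C^2}\big),\\
\operatorname{Jac}_P\pi&=\det(\mathrm{Id}-T)^{1/2}/\det G=1+O(e+\lambda|z|^2).
\end{aligned}\tag{4.3}$$

To verify these formulas (cf. [BDF] and [O1, §2.1]), note that moving $\pi(X)$ with velocity $\tau$, and $z$ by normal parallel transport, moves $X$ with velocity $G\tau$. So for tangent $\tau$ and normal $\nu$,
$$\begin{aligned}
D_{G\tau}z&=-A_z\tau,& D_\nu z&=\nu,\\
D_{G\tau}(GY)&=G\nabla_\tau Y-(\nabla_\tau A)_zY+\mathrm{II}(\tau,GY),& D_\nu(GY)&=-A_\nu Y,\\
D_{G\tau}\hat\eta&=\nabla_\tau\eta-A_\eta\tau-\textstyle\sum_i\big(\langle z,\nabla^2_{\tau,i}\eta\rangle\tau_i+\langle z,\nabla_i\eta\rangle\mathrm{II}(\tau,\tau_i)\big),& D_\nu\hat\eta&=-\textstyle\sum_i\langle\nu,\nabla_i\eta\rangle\tau_i .
\end{aligned}$$
The tangential block of $P$ is $\mathrm{Id}-T$, its normal block has trace $e$, and its mixed blocks are $O(\sqrt e)$. The two mixed blocks of $D(GY)$ are negative transposes of each other up to $O(\lambda|z||Y|)$. The same holds for $D\hat\eta$ up to $O(|z|\|\eta\|_{C^1})$. Finally $\operatorname{tr}A=0$, and the Codazzi equation shows that $\tau\mapsto(\nabla_\tau A)_zY$ is trace free. This gives (4.3).

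Since $z=\nabla|z|^2/2$, the first line of (4.3) gives the usual Caccioppoli and mean value inequalities (cf. [BDF]):
$$\int\chi^2e\,d\mu\le C\int(\chi^2+|\nabla\chi|^2)|z|^2d\mu,\qquad |z(X)|^2\le Cl^{-m}\int_{\mathbf B_l(X)}|z|^2d\mu . \tag{4.4}$$
Here $X\in\operatorname{spt}\mu$, and both $\operatorname{spt}\chi$ and the ball lie above $B_{1-s/20}$. In particular $e+|z|^2$ has integral $O^*(\delta^2)$ above $B_{1-s/10}$.

**Lemma 4.1.** *We have $|M|(\bar B_{1-s})=O^*(\delta^2)$. For functions $\phi\ge0$ and tangent fields $Y$ supported in $\bar B_{1-s}$, with $C^1$ norm at most one,*
$$\begin{aligned}
&\text{(a)}\quad \int\big(\phi e+\langle Pz,\nabla\phi\rangle\big)d\mu=O\Big(\lambda\int\phi|z|^2d\mu\Big)+O^*(\delta^3),\\
&\text{(b)}\quad \int\big(|z|^2\operatorname{div}_SY+2\langle Pz,Y\rangle\big)d\mu=O^*(\delta^3),\\
&\text{(c)}\quad \int\operatorname{div}_SY\,dM-\int T:\nabla Y\,d\mu=O\Big(\lambda\int|Y|(e+|z|^2)d\mu\Big)+O^*(\delta^3),\\
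&\text{(d)}\quad \int\phi\,d|M|\le C\int\phi(e+\lambda|z|^2)d\mu+O^*(\delta^{5/2}),\\
&\text{(e)}\quad 2\int\phi\,dM\le\int\phi\Big(e+\frac{Ce}{\log^2\delta}+C\lambda|z|^2\Big)d\mu+O^*(\delta^{5/2}).
\end{aligned}$$

*Proof.* For (a)–(c), test stationarity with $\phi z$, $|z|^2GY$ and $GY$. Use (4.3), the bound $|z|\le\delta$, and $\int\operatorname{div}_SY\,d\operatorname{vol}_S=0$.

Put $l=\delta^{1/2}$ and $E=\pi_\#((e+\lambda|z|^2)\mu)$. For $y_0\in B_{1-s/2}$, (4.2) and (4.4) give $E(B_{20l}(y_0))\le C\delta l^m$.

Apply Lemma 2.1, rescaled, to $\mathcal A^{-1}\pi_\#\mu$ on this ball. Its first hypothesis follows from the second line of (4.3), since $\operatorname{div}_S(\mathcal A^{-1}Y)=\mathcal A^{-1}\operatorname{div}Y$ in coordinates. Its second follows from the fourth line and the area formula. The resulting integers agree for nearby centers, so they all coincide, and they equal $Q$ by (4.2). Thus
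$$|M|(B_{10l}(y_0))\le CE(B_{20l}(y_0)).$$

Take a lattice partition of unity $\chi_i$, with $\operatorname{spt}\chi_i\subset B_{l/2}(y_i)$ and $\operatorname{Lip}\chi_i\le C/l$. Replacing $\phi$ by $\phi(y_i)$ on each $B_{20l}(y_i)$ costs in total $Cl\,E(B_{1-s/2})=O^*(\delta^{5/2})$. Summing proves the first assertion and (d).

For (e), dilate everything by $\lambda$. The dilated graph has $C^J$ norm at most $C\lambda$. Apply Theorem S to each $\chi_i$, with
$$d_i=C'l^{-m}E(B_{20l}(y_i))+\delta^3\in[\delta^3,C\delta]$$
and $C'$ a large constant. Its last hypothesis holds because $\lambda(l+\delta)\le\delta^{3/7}$. In the original units, the term $C|z|^2$ becomes $C\lambda^2|z|^2$. Multiply by $\phi(y_i)$ and sum. ∎

### 4.3 Frequency quantities

Put $\xi=\nabla^S(|y|^2/2)$ and $a=|\xi|^2/|y|^2$, with $a(0)=1$. The factor $a$ is used as in [GL]. For $\frac12\le t\le1-s$ define
$$H=t^{-m-2}\!\int a\psi_t|z|^2d\mu,\qquad I=t^{-m-2}\!\int\psi_t\langle Pz,\xi\rangle\,d\mu,\qquad R=t^{-m-2}\!\int a^{-1}\psi_t|\xi^\perp|^2d\mu,$$
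$$D=t^{-m}\!\int\phi_t\,e\,d\mu,\qquad F=2t^{-m}\!\int\phi_t\,dM .$$
These quantities are scale invariant. Since $\langle Pz,\xi\rangle=-\langle z,\xi^\perp\rangle$, we have $I^2\le HR$. Up to additive errors $O^*(\delta^{5/2})$,
$$\begin{gathered}
D=I+O(\lambda H),\qquad \dot H=2I-2H+O(\lambda H),\\
\dot F=2R-2D+O(\lambda H+\lambda D),\qquad F\le D+CD/\log^2\delta+C\lambda H .
\end{gathered}\tag{4.5}$$

The first and last relations are Lemma 4.1(a) and (e), because $\nabla\phi_t=-\psi_t\xi/t^2$ and $\phi_t\le\psi_t$. The second is (b) for $\psi_t\xi$, whose divergence is $a(m\psi_t-\dot\psi_t)+O(\lambda\psi_t)$.

For the third, the Lipschitz field $Y=\xi/a$ satisfies $\nabla Y=\mathrm{Id}+O(\lambda)$ and $\langle Y,\nabla\phi_t\rangle=-\dot\phi_t$. Apply (c) to $\phi_tY$, and use (d) for the error against $M$. To justify this at $y=0$, mollify $Y$; the mollified fields converge uniformly and keep the derivative bound.

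### 4.4 Improving a fit

We use the following standard interior estimate. Let $B'\subset B$ be concentric balls of radius at most one, whose radii differ by $\varsigma$. Let $v$ be either the difference of two solutions of the minimal surface system on $B$ with small $C^2$ norm, or a distributional solution of the system linearized at one such solution. Then
$$\|v\|_{C^J(B')}\le C\varsigma^{-C}\sup\{|v(\zeta)|:\zeta\in C_c^\infty(B),\ \|\zeta\|_{C^2}\le1\}. \tag{4.6}$$
Indeed, $v$ solves a strongly elliptic linear system. On balls of radius $\varsigma/2$ centered in $B'$, its rescaled coefficients are bounded in every $C^k$.

The next lemma corrects a minimal graph by a Jacobi field, in the spirit of [BDF, O1].

**Lemma 4.2.** *If $K$ is large, there is a solution $\tilde f$ of the minimal surface system on $\bar B_{1-s}$ with*
$$\|\tilde f-f\|_{C^J(\bar B_{1-s})}\le s\delta^{4/3},\qquad |\mathcal B_{\tilde f}(\zeta)|\le\delta^{7/4}\|\zeta\|_{C^2}\quad(\zeta\in C^2_c(B_{1-s};\mathbb R^n)).$$
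*Let $\tilde H,\tilde F$ be formed with $\tilde f$ and the restriction of $V$ to $B_{1-s}\times\mathbb R^n$. Then $|\tilde H-H|+|\tilde F-F|\le C\delta^{7/3}$ for $\frac12\le t\le1-\frac54s$.*

*Proof.* Let $L$ be the linearization at $f$ of the minimal surface operator $\partial_i(\mathcal Ag^{ij}\partial_jf)$, where $g$ is the induced metric. It is formally self-adjoint and is a small perturbation of $\Delta$.

Let $\eta$ be the normal part of $(0,\zeta)$. Linearizing the mean curvature vector shows that the $\mathbb R^n$-component of $\mathcal J\eta$ is $\mathcal A^{-1}L\zeta$. Define $\Lambda(\zeta)=Q^{-1}\mathcal B_f(\mathcal A^{-1}\zeta)$. The third line of (4.3), together with (4.1) and $|x-y|\le\delta$, gives
$$|\Lambda(L\zeta)|\le O^*(\delta^2)\|\zeta\|_{C^3}\qquad(\zeta\in C_c^3(B_{1-s/10})).$$

Let $L^{-1}$ solve the Dirichlet problem on $B_1$. Choose a standard cutoff $\chi\in C_c^\infty(B_{1-s/10})$ equal to one on $B_{1-s/5}$, and define the distribution
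$$v(\zeta)=\Lambda(\zeta)-\Lambda\big(L(\chi L^{-1}\zeta)\big).$$
Schauder estimates give $|(v-\Lambda)(\zeta)|\le O^*(\delta^2)\|\zeta\|_{C^2}$. Also $v(L\zeta)=0$ for $\zeta\in C_c^\infty(B_{1-s/5})$. By (4.6), $v$ is a smooth solution of $Lv=0$ with $\|v\|_{C^J(B_{1-s/2})}=O^*(\delta^{3/2})$.

The contraction principle now gives a solution of the minimal surface system on $B_{1-s/2}$ of the form $\tilde f=f+v+O^*(\delta^3)$ in $C^{2,1/2}$. The first estimate follows from (4.6).

By Lemma 4.1 and $|x-y|\le\delta$,
$$\int\varphi(x)\,d\mu=Q\int\varphi\mathcal A\,dx+O(\delta)\|\varphi\|_{C^1}\qquad(\varphi\in C^1_c(B_{1-s})).$$
Apply this with $\varphi=\langle\zeta,\tilde f-f\rangle$. We obtain
$$\mathcal B_{\tilde f}(\zeta)=(\Lambda-v)(Q\mathcal A\zeta)+O^*(\delta^2)\|\zeta\|_{C^1}=O^*(\delta^2)\|\zeta\|_{C^2},$$
which gives the second estimate.

Put $\epsilon=\delta^{4/3}$. On the supports of the weights, $\big||\tilde z|-|z|\big|\le\epsilon$ and $|\tilde y-y|\le C\delta$. The two factors $a$ differ by $O(\delta^{1/2})$ outside $\{|y|\le\delta^{1/2}\}$, and that set has mass $O(\delta)$. Hence $|\tilde H-H|\le C\delta\epsilon$.

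For $F$, let $\Phi$ be the restriction of $\tilde\pi$ to $S$. In coordinates it is $O(\epsilon)$-close to the identity in $C^1$. Its Jacobian is $1+O(\epsilon^2)$, by the last line of (4.3) for $\tilde S$. The curve $c(u)=\tilde\pi(\pi(X)+uz)$ satisfies
$$|c(0)-\pi(X)|\le\epsilon,\qquad |c'|\le C\delta\big(\epsilon+|c-\pi(X)|\big).$$
So $\tilde\pi(X)=\Phi(\pi(X))+O(\delta\epsilon)$. Therefore
$$\int\phi_t\,d\tilde M=\int\phi_t\circ\Phi\,dM+O(\delta\epsilon)=\int\phi_t\,dM+O(\delta\epsilon).\qquad∎$$

## 5. Frequency at a branch point with power decay

**Proposition 5.1.** *Let $V$ be stationary, and let $p$ be a singular point at which the conclusion of Theorem B holds with $\mathcal C_p=Q|\Pi|$. There are $b_0,C>0$ with the following property. For each small $r$ there are a number $0<h(r)\le r^{b_0}$ and a minimal graph $S_r$ over the closed unit ball of $\Pi$, of $C^J$ norm at most $r^{b_0}$. With $z,T,M$ formed from $S_r$ and $V_{p,r}$ near the origin:*

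1. *$|z|\le Ch(r)$ on $\operatorname{spt}\mu_{p,r}\cap\mathbf B_{1/2}$, and $\int_{\mathbf B_{1/8}}|z|^2d\mu_{p,r}\ge h(r)^2/C$.*
2. *$|\int\langle\zeta,z\rangle\,d\mu_{p,r}|\le Ch(r)^{5/4}\|\zeta\|_{C^2}$ for $\zeta\in C^2_c(\mathbf B_{1/2};\mathbb R^{m+n})$.*
3. *$h(\theta r)\le\theta^{b_0}h(r)$ for $0<\theta\le1$.*
4. *$|M|(B_{3/8})\le Ch(r)^2$. Along a subsequence of any $r_j\to0$, the measures $h(r_j)^{-2}\pi_\#(|z|^2\mu_{p,r_j})$ converge on $B_{3/8}$ to the component $\mathsf h\ne0$ of a model.*

*Proof.* Take $p=0$ and $\Pi=\mathbb R^m$. Put $\beta=\alpha/2$ and $b=\beta/8$. For small $r$, the restriction of $V_{0,r}$ to the product of the unit balls of $\mathbb R^m$ and $\mathbb R^n$ is stationary in $B_1\times\mathbb R^n$ and satisfies (4.2). We always use this restriction.

We choose $K$ large depending only on $m,n,Q$, and then the initial radius $r_0$ small. Multiplicative constants may now depend on $K$ and $\alpha$. Exponents written $s^C$ do not.

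**Step 1: a sequence of fits.** We construct $r_k$, $\delta_k=s_k^K\le r_k^\beta$ and $f_k$ such that $f_k^*(x)=f_k(r_kx)/r_k$ is an $(s_k,r_k^{\beta/J})$-fit for $V_{0,r_k}$.

Start with $f_0=0$ and $\delta_0=r_0^\beta$. This is a fit because $|x'|\le\delta_0^2$ on the support. Given stage $k$, put $r_{k+1}=(1-s_k)r_k$, obtain $f_{k+1}$ from Lemma 4.2, and set
$$\delta_{k+1}=\max\Big\{2^{-K}\delta_k,\ \sup_{\operatorname{spt}\mu_{0,r_{k+1}}}|x'-f^*_{k+1}(x)|\Big\}.$$
Call $k+1$ *active* if the second entry attains the maximum. We have $s_k/2\le s_{k+1}\le2s_k$, with equality on the left if $k+1$ is not active. The second and third conditions for a fit hold by construction.

For the first condition, write $r=r_{k+1}$. For $2\le j\le J$,
$$|D^jf_{k+1}^*|\le\sum_{i\le k}s_ir_i^{4\beta/3}\frac r{r_i}\le r\int_r^\infty u^{4\beta/3-2}du\le Cr^{4\beta/3}.$$
So $f^*_{k+1}$ is within $Cr^{4\beta/3}$ of an affine map $\ell$ in $C^J$. Test $\mathcal B_{f^*_{k+1}}$ with $\chi\ell$, for a fixed cutoff $\chi\ge0$. Since $V_{0,r}$ is close to $Q|\Pi|$,
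$$\|\ell\|^2\le C\int\chi|\ell|^2d\mu_{0,r}\le C\|\ell\|\big(r^\alpha+r^{4\beta/3}+\delta_k^{7/4}\big).$$
Hence $\|f_{k+1}^*\|_{C^J}\le Cr^{4\beta/3}\le r^\beta$ and $\delta_{k+1}\le r^\beta$. This closes the induction.

If $\sum s_k<\infty$, then $r_k$ has a positive limit, and $f_k$ converges in $C^J$ to a minimal graph containing the support near $0$. By the constancy theorem, $0$ would be regular. So $\sum s_k=\infty$. Consequently $r_k\to0$, $s_k\to0$, and infinitely many indices are active.

**Step 2: differential inequalities.** On $\mathcal I_k=[r_{k+3},r_{k+2}]$ the five quantities of §4.3 are defined both for $f_k$ and for $f_{k+1}$. Take their convex combination, with a coefficient affine in $r$, using $f_k$ at the upper endpoint and $f_{k+1}$ at the lower. Interpolate $s_k$ and $s_{k+1}$ in the same way, and put $\delta(r)=s(r)^K$ and $\lambda(r)=r^{\beta/J}$.

This defines locally Lipschitz functions $H,F$ on $(0,r_2]$. The inequality $I^2\le HR$ is preserved. By Lemma 4.2, interpolation changes $\dot H$ and $\dot F$ by $O^*(\delta^{7/3})$. Eliminating $D$ from (4.5), we get almost everywhere
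$$\begin{aligned}
\dot H&=2I-2H+O(\lambda H+\delta^{9/4}),\\
\dot F&=2R-2I+O(\lambda H+\lambda|I|+\delta^{9/4}),\\
F&\le I+C|I|/\log^2\delta+C(\lambda H+\delta^{9/4}).
\end{aligned}\tag{5.1}$$
Also $H+|F|\le\delta\le Cr^\beta$.

If $i\ge4$ is active, then
$$s_i^{m+4}\delta_i^2\le H\le s_i^{-1}\delta_i^2\qquad\text{on }\mathcal I_{i-4}=[r_{i-1},r_{i-2}]. \tag{5.2}$$
The upper bound is immediate. For the lower bound, some support point above $B_{r_i}$ has distance at least $\delta_ir_i/4$ from the graphs of $f_{i-4}$ and $f_{i-3}$, by Lemma 4.2. Apply the mean value inequality on the ball of radius $s_ir_i/10$ about it. On the support in this ball, $\psi_r\ge s_i^3/C$.

Call $r$ *good* if $H\ge\delta^{21/10}$. Put
$$w=F/H-1,\qquad \gamma=\dot H/(2H),\qquad \omega=C/\log^2H,\qquad \varepsilon=C/\log^2r .$$
With suitable constants, (5.1) and $I^2\le HR$ give, at almost every good radius,
$$\dot w\ge2\gamma(\gamma-w)-\varepsilon(1+|\gamma|),\qquad w\le\gamma+\omega|\gamma|+\varepsilon . \tag{5.3}$$

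Suppose also that $w\ge b$. Then $\gamma\ge w/2$. If $\gamma\ge2w$, then $\dot w\ge0$. If $\gamma\le2w$, then $\dot w\ge-w(4\omega\gamma+C\varepsilon)$. In both cases
$$(\log w)^{\boldsymbol\cdot}\ge-C\Big(\frac1{|\log H|}+\frac1{|\log r|}\Big)^{\boldsymbol\cdot}.$$
Since $r_0$ is small, we conclude:
$$\text{if all radii in }[r',r'']\text{ are good and }w\ge b\text{ there, then }w(r')\le2w(r''). \tag{5.4}$$

**Step 3: the frequency is bounded.** Choose an active $k_0\ge4$ such that $s_j\le s_*:=s_{k_0}$ for all $j\ge k_0$. To find one, maximize $s_j$ over all indices from some active index onward; a maximizing index is active.

The interval $\mathcal I_{k_0-4}$ has logarithmic length at least $s_*/4$. By (5.2) it consists of good radii, and it contains an $r_*$ at which (5.3) holds and $\gamma\le2(m+5)|\log s_*|/s_*$. Thus
$$w(r_*)\le w_0/4,\qquad w_0:=20(m+5)|\log s_*|/s_* .$$
For $r\le r_*$ we have $s(r)\le16s_*$, so $w_0\le s(r)^{-2}$.

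Put $\hat H=(1+2w_0)H-F$. We claim that for all $r\le r_*$,
$$F\le(1+w_0)H,\qquad \hat H\ge\delta^{41/20}. \tag{5.5}$$
Both inequalities are strict at $r_*$. By continuity, it suffices to assume them on $[r,r_*]$ and show that both are strict at $r$.

Wherever $F\ge H$ on this interval, we have $H\ge\hat H/(2w_0)\ge\delta^{21/10}$, so the radius is good. Therefore (5.4) gives $F(r)\le(1+w_0/2)H(r)$. Since $\hat H>0$, the first inequality is strict.

Next, $\hat H\ge w_0H$ on $[r,r_*]$, and (5.1) gives there
$$\dot{\hat H}\le9w_0|I|-2R+Cw_0\delta^{9/4}\le\tfrac{81}8w_0^2H+Cw_0\delta^{9/4}\le11w_0\hat H . \tag{5.6}$$
Let $r\in\mathcal I_k$ with $k\ge k_0-4$, and let $i\ge k_0$ be the largest active index not exceeding $k+4$. Choose $r'\in\mathcal I_{i-4}\cap[r,r_*]$. Since $s_j=2^{i-j}s_i$ for $i\le j\le k+4$,
$$\log(r'/r)\le16s_i,\qquad s(r)\le16s_i .$$
Also $w_0s_i\le20(m+5)|\log s_i|$, because $s_i\le s_*$. By (5.6) and (5.2),
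$$\hat H(r)\ge e^{-176w_0s_i}H(r')\ge s_i^{C(m)}\delta_i^2>\delta(r)^{41/20},$$
provided $K$ is large. This proves (5.5), and (5.6) holds on all of $(0,r_*]$. From now on constants may depend on $w_0$.

**Step 4: the frequency exceeds one.** We claim that $F>(1+b)H$ on $(0,r_*]$. If this fails at one radius, (5.4) gives $F\le(1+2b)H$ at all smaller radii.

Put $c=1+3b$ and $\Gamma=cH-F$. At these radii $\Gamma\ge bH$, so $\delta^{41/20}\le\hat H\le C\Gamma$. With $\Delta_c=R-2cI+c^2H\ge0$, we have $(I-cH)^2\le H\Delta_c$, and hence $|I|\le CH+\Delta_c$. The computation (3.3), now with the errors of (5.1), gives
$$\dot\Gamma-6b\Gamma\le-2\Delta_c+C\varepsilon(H+|I|)+C\delta^{9/4}\le C\varepsilon\Gamma$$
for small $r$. Since $\int_0\varepsilon\,dr/r<\infty$, this implies $\Gamma\ge r^{6b}/C$. That contradicts $\Gamma\le Cr^{\beta}=Cr^{8b}$.

Thus $b<w\le w_0$, the functions $H$ and $\hat H$ are comparable, and all small radii are good. By (5.3), $\gamma\ge b/2$. For $h=\sqrt H$ we obtain
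$$h(\theta r)\le\theta^{b/2}h(r),\qquad h(r)\le Ch(r/10),\qquad \delta(r)^{41/20}\le Ch(r)^2. \tag{5.7}$$

**Step 5: conclusion.** For $r\in\mathcal I_k$ let $S_r$ be the graph of $f_k$, rescaled by $1/r$. Assertion (3) and the bounds by $r^{b_0}$ hold for small $b_0$. By (5.7), $\delta^{4/3}\le Ch^{5/4}$ and $\delta^{9/4}=o(h^2)$.

The value of $H(r)$ formed with $f_k$ alone is therefore $(1+o(1))h(r)^2$. The upper bound in (1) follows from (4.4).

Sum the estimate of Lemma 4.2 over the steps from $r$ to $r/10$; the corresponding $s_j$ have bounded sum. The fits used at radius $r/10$ differ from $f_k$ by at most $Crh(r)^{5/4}$. The lower bound in (1) now follows from the middle inequality of (5.7). Assertion (2) follows from the third condition for a fit and (4.1).

For (4), let $\partial_1,\dots,\partial_m$ be the coordinate fields of $S_r$, and consider
$$\pi_\#(|z|^2\mu_{0,r}),\qquad \pi_\#(\langle Pz,\partial_i\rangle\mu_{0,r}),\qquad \pi_\#(T(\partial_i,\partial_j)\mu_{0,r}),\qquad 2M .$$
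By (1), (4.4) and Lemma 4.1(d), these have mass at most $Ch^2$ on $B_{3/8}$. Divide by $h^2$ and take weak limits $\mathsf h,\mathsf j,\mathsf T,\mathsf m$.

The matrix in (3.1) is nonnegative because $c^2|z|^2+2c\langle Pz,v\rangle+|v^\perp|^2=|cz-v^\perp|^2$ for $c\in\mathbb R$ and $v$ tangent to $S_r$. The other conditions in (3.1) are the limits of Lemma 4.1(a)–(e). Finally $\mathsf h\ne0$ by (1). ∎

## 6. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** By Theorem B, Proposition 5.1 applies at every point of $\operatorname{Sing}_{\rm flat}V\setminus Z$. This set is a countable union of sets $\Sigma$ on each of which the proposition holds with the same $Q,b_0,C$ and the same range of radii. Write $h(p,r)$ for the function associated with $p$.

Suppose $\mathcal H^\sigma(\Sigma)>0$ for some $\sigma>m-2$. Choose $p_0$ and $r_j$ by (H), with limit set $\Sigma_\infty$, and take the tangent plane at $p_0$ to be $\mathbb R^m$. Then $\Sigma_\infty\subset\bar B_{1/8}$. Put $\mu_j=\mu_{p_0,r_j}$ and $h_j=h(p_0,r_j)$. Let $f_j$ be the function whose graph is $S_{r_j}$, with area element $\mathcal A_j$ and normal displacement $z_j$.

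Pass to a model with $\mathsf h\ne0$, as in Proposition 5.1(4). We show that every $q\in\Sigma_\infty$ satisfies (3.2). This will contradict Proposition 3.1.

Choose $p_j\in\Sigma$ with $q_j=(p_j-p_0)/r_j\to q$. Fix $0<\theta\le1/8$ and put $h_j^\theta=h(p_j,\theta r_j)$. View the minimal graph associated with $(p_j,\theta r_j)$ in the coordinates of $\mu_j$, and let $z_j^\theta$ be the normal displacement from it.

The supports of $\mu_j$ converge to $\mathbb R^m$. By Proposition 5.1(1), the tangent planes at $p_j$ therefore converge to $\mathbb R^m$ as well. So over $B_{\theta/2}(q)$ this surface is the graph of a function $f_j^\theta$ tending to zero in $C^J$. Put $v_j=f_j^\theta-f_j$.

Let $\zeta\in C_c^\infty(B_{\theta/3}(q);\mathbb R^n)$ with $\|\zeta\|_{C^2}\le1$. For each of $f=f_j$ and $f=f_j^\theta$, apply Proposition 5.1(2) to the normal field $(-Df^t\zeta,\zeta)$, extended vertically and cut off away from the support. By (4.1),
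$$\int\langle\zeta(x),x'-f(x)\rangle\,d\mu_j=o(h_j+h_j^\theta),$$
uniformly in $\zeta$, where the integral is over $\mathbf B_{1/2}$. Subtracting the two estimates gives $\int\langle\zeta,v_j\rangle(x)\,d\mu_j=o(h_j+h_j^\theta)$.

By Proposition 5.1(1) and (4) at $p_0$, this integral differs from $Q\int\langle\zeta,v_j\rangle\mathcal A_j\,dx$ by at most $Ch_j\|v_j\|_{C^1}=o(h_j)$. The interior estimate (4.6) now gives $\sup_{B_{\theta/4}(q)}|v_j|=o(h_j+h_j^\theta)$. Hence
$$\big||z_j|-|z_j^\theta|\big|=o(h_j+h_j^\theta)\qquad\text{on }\operatorname{spt}\mu_j\cap\mathbf B_{\theta/8}(q_j). \tag{6.1}$$

First take $\theta=1/8$. Combine (6.1) with the lower bound of Proposition 5.1(1) at $p_j$ and its upper bound at $p_0$. This gives $h_j^{1/8}\le Ch_j$ for large $j$. By Proposition 5.1(3), $h_j^\theta\le C\theta^{b_0}h_j$ for all $\theta\le1/8$.

For any fixed such $\theta$, (6.1) and the upper bound at $p_j$ then give
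$$|z_j|\le\big(C\theta^{1+b_0}+o(1)\big)h_j\qquad\text{on }\operatorname{spt}\mu_j\cap\mathbf B_{\theta/8}(q_j).$$
In the limit, $\mathsf h(B_{\theta/10}(q))\le C\theta^{m+2+2b_0}$, with $C$ independent of $\theta$. This is (3.2), and the contradiction proves the theorem. ∎

**Proof of Corollary C.** For (1), remove $Z\cup\operatorname{Sing}_{\rm flat}V$ and apply Theorems A and B. Statement (3) follows from (1). For (2), the points with no planar tangent cone form a countably $(m-1)$-rectifiable set by [NV]. The remaining singular points are $\mathcal H^{m-1}$-null by Theorem A. ∎

## References

- [All72] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).
- [All86] W. K. Allard, *An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled*, Proc. Sympos. Pure Math. 44 (1986).
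- [AA] W. K. Allard, F. J. Almgren, *The structure of stationary one dimensional varifolds with positive density*, Invent. Math. 34 (1976).
- [Alm] F. J. Almgren, *Almgren's Big Regularity Paper*, World Scientific, 2000.
- [BMW] S. Becker-Kahn, P. Minter, N. Wickramasekera, *On the nature of stationary integral varifolds near multiplicity 2 planes*, arXiv:2507.13148.
- [BDF] C. Brena, C. De Lellis, F. Franceschini, *$C^\infty$ rectifiability of stationary varifolds*, arXiv:2503.00649.
- [DS] C. De Lellis, E. Spadaro, *Regularity of area minimizing currents I–III*, Geom. Funct. Anal. 24 (2014); Ann. of Math. 183 (2016).
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [GL] N. Garofalo, F.-H. Lin, *Monotonicity properties of variational integrals, $A_p$ weights and unique continuation*, Indiana Univ. Math. J. 35 (1986).
- [HS24] J. Hirsch, L. Spolaor, *Dimension of the singular set for 2-valued stationary Lipschitz graphs*, arXiv:2401.00279.
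- [HS25] J. Hirsch, L. Spolaor, *Measure 0 of the singular set for 2-valued stationary hypercurrents*, arXiv:2509.05544.
- [KMW] B. Krummel, P. Minter, N. Wickramasekera, *A branch set stratification for stationary varifolds with epsilon-regularity*, arXiv:2606.01511.
- [Lu] M. Luchese, *Perturbative Schauder estimates for Q-valued quasilinear elliptic systems and a sharp dimension bound for branch sets of stationary graphs*, arXiv:2609.12950.
- [MW] P. Minter, N. Wickramasekera, *A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod p*, J. Amer. Math. Soc. 37 (2024).
- [NV] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020).
- [O1] OpenAI, *Almost-everywhere regularity of stationary integral varifolds*, preprint, 23 September 2026, github.com/openai/math.
- [O2] OpenAI, *A codimension-one bound for the singular set of a stationary integral varifold*, preprint, 5 October 2026, github.com/openai/math.
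- [Si83] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.
- [Si93] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).
- [SW] L. Simon, N. Wickramasekera, *A frequency function and singular set bounds for branched minimal immersions*, Comm. Pure Appl. Math. 69 (2016).
- [Wh] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).
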